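\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wto}{\rightharpoonup}

\title[The KPZ fixed point with a heat bath]{Derivation of the KPZ fixed point on the line with a heat bath at the origin}
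\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We couple one site of the totally asymmetric simple exclusion process on $\Z$ to a heat bath of density $1/2$ and strength $\theta$. We determine the $1{:}2{:}3$ scaling limit for every strength, from equilibrium and from step initial data. On the spatial scale $n$ the limit depends only on $c=\lim\theta\sqrt n$. For $c=0$ it is the KPZ fixed point. For $c=\infty$ it is a pair of \emph{independent critical half-space KPZ fixed points}. In particular, an arbitrarily weak fixed bath replaces the Tracy--Widom GUE law of the current by two independent GOE laws. For $0<c<\infty$ we obtain a \emph{new one-parameter family of processes}, Markov and Brownian in space at equilibrium, which under rescaling flows from the first limit to the second. No exact formula for the process with the bath is used.
\end{abstract}
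\maketitle

\section{Introduction}

The fluctuations of a conserved quantity in a one-dimensional driven system are expected to be universal. If the asymmetry is sent to zero at the appropriate rate, the limit is the stochastic Burgers equation (SBE), the gradient of the Kardar--Parisi--Zhang (KPZ) equation. If the asymmetry is kept fixed, the limit should be the KPZ fixed point. These are the weak and the strong universality conjectures. In the presence of a boundary they are understood to different degrees.
\begin{itemize}
\item[1.] In the weak regime the limit solves an equation. Energy solutions \cite{GJ,GP} give a robust way to derive it, also with Dirichlet conditions \cite{GPS}. See \cite{Y} for a recent universality result on the half-line.
\item[2.] In the strong regime the limits are the KPZ fixed point \cite{MQR} and the directed landscape \cite{DOV}. Following the one-point results of \cite{BR,BBCS}, their half-space versions were constructed in \cite{Z,DZ26}; see also \cite{Ch}. These works start from models that already live on a half-line and have an exactly solvable boundary.
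\end{itemize}

Bernardin, Djurdjevac, Gon\c calves and Schnee \cite{BDGS} ask when a microscopic perturbation \emph{creates} a boundary. They attach a heat bath of strength $n^{-\delta}$, moving along a characteristic, to one site of a weakly asymmetric oscillator chain. They find the SBE on the line for a weak bath and the SBE with a Dirichlet condition for a strong one, with threshold $\delta=1$. The strongly asymmetric part of their phase diagram is left open.

We answer this question at full asymmetry for the totally asymmetric simple exclusion process (TASEP). At density $1/2$ the characteristics are vertical, so the bath stays at the origin. The generator is
\begin{equation}\label{gen}
L_\theta f(\eta)=\sum_{x\in\Z}\eta_x(1-\eta_{x+1})\big[f(\eta^{x,x+1})-f(\eta)\big]+\theta\,(E_0f-f)(\eta),
\end{equation}
where $\eta^{x,x+1}$ has the two occupation variables exchanged and $E_0$ averages over $\eta_0\in\{0,1\}$. We look at distances of order $n$ and times of order $n^{3/2}$. For $\theta=cn^{-\delta}$ the result is the following.
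\begin{center}
\begin{tabular}{c|l}
$\delta>1/2$ & the KPZ fixed point on $\R$\\
$\delta=1/2$ & a new process $\fh^c$, the KPZ fixed point with a heat bath\\
$\delta<1/2$ & two independent critical half-space KPZ fixed points
\end{tabular}
\end{center}
The reason for the threshold is that a second class particle spends a time of order $t^{1/3}$ at the origin up to time $t$, and is killed there at rate $\theta$.

The paper has two main contributions. The first is the construction of $\fh^c$. It plays the role that the Robin condition plays for diffusive systems with a critical slow bond \cite{FGN}. Since there is no stochastic equation to perturb, we identify it through a Duhamel formula around the KPZ fixed point. The second is the derivation of the half-space fixed point from a dynamics for which no exact solution is known, and in which particles cross the origin freely. The best known local defect of TASEP, the slow bond \cite{BSS14}, changes the macroscopic current. The bath preserves both the current and the invariant measure, and is visible only in the fluctuations.

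Some of the methods have precedents. Semigroups of exclusion processes were compared in $L^2$ of the Bernoulli measure by Quastel and Sarkar \cite{QS}, and an exchange of dynamics over short time intervals was used by Dauvergne and Zhang \cite{DZ24}. Comparison with stationary processes of nearby density goes back to \cite{BS,CP}. Coalescence estimates in last passage percolation related to those of Appendix~\ref{app:B} are in \cite{BSS19,SS}. What makes the comparison succeed here is an estimate for two copies of the dynamics with the same initial configuration. It is combined with a covariance identity showing that the bath absorbs nearly all second class particles that come close to it.

Our proofs use the variational structure of TASEP. They do not cover the oscillator chain of \cite{BDGS}, nor arbitrary initial data.

\medskip
\textbf{Outline of the paper.} Section~\ref{sec:2} contains the model and the results. In Section~\ref{sec:3} we construct limit points for $c<\infty$ and find the equation they satisfy. In Section~\ref{sec:4} we show that the limit is unique for every $c\in[0,\infty]$. Section~\ref{sec:5} treats step initial data. The microscopic estimates are proved in the appendices, which depend only on Sections~\ref{sec:model}--\ref{sec:known}.

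\medskip
\textbf{Notation.} We write $A\lesssim B$ for $A\le CB$, where the constant $C$ may change from line to line. The Bernoulli$(1/2)$ product measure on $\{0,1\}^\Z$ is $\nu$, and $\bar\eta_x=\eta_x-\frac12$. We use $\ip\cdot\cdot$ and $\|\cdot\|$ for the $L^2$ product and norm. We set $\nabla_xf=f|_{\eta_x=1}-f|_{\eta_x=0}$, and $E_R$ denotes the average over the variables $\eta_x$, $|x|\le R$. The word \emph{free} refers to $\theta=0$. The parameter $n$ tends to infinity along any sequence of reals, and we omit integer parts where they play no role.

\section{The model and main results}\label{sec:2}

\subsection{Description of the model}\label{sec:model}
The bond $(y,y+1)$ is labelled $y$ and carries a Poisson clock of rate one. When it rings, a particle at $y$ jumps to $y+1$ if that site is empty. At the rings of a further clock of rate $\theta$, the variable $\eta_0$ is replaced by a fair coin. We allow $\theta=\infty$, meaning that $\eta_0$ is a fresh coin each time it is consulted. The two half-lines then evolve independently: site $1$ is filled, and site $-1$ is emptied, at rate $1/2$. All processes are coupled through the same clocks and coins. For a given $\theta$, this coupling preserves the order of configurations and does not increase the number of discrepancies.

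Let $P^\theta_t$ be the semigroup. It preserves $\nu$. Its adjoint $P_t^{\theta*}$ is its image under $x\mapsto-x$, so each estimate below has an adjoint version. The dynamics is invariant under $\eta_x\mapsto1-\eta_{-x}$, so each statement about the right half-line has a version on the left.

Two configurations that differ only at $x$ differ at time $t$ in at most one site $X_t$, the \emph{second class particle}. It is killed if the bath rings while it is at the origin. We denote its law by $\PP_{\eta,x}$, and functions of $X_t$ are set to zero after killing. Then
\begin{equation}\label{grad}
\nabla_xP_t^\theta f(\eta)=\E_{\eta,x}\big[\nabla_{X_t}f(\eta(t))\big],\qquad
S^\theta_t(x,y):=\int\PP_{\eta,x}(X_t=y)\,d\nu=4\ip{\bar\eta_x}{P_t^\theta\bar\eta_y}.
\end{equation}
For $\theta<\infty$, Duhamel's formula reads
\begin{equation}\label{duh}
\ip g{P^\theta_tf}=\ip g{P^0_tf}-\frac\theta4\int_0^t\ip{\nabla_0P^{0*}_{t-s}g}{\nabla_0P_s^\theta f}\,ds .
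\end{equation}
For increasing $f$ and $g$ the integrand is nonnegative. Hence
\begin{equation}\label{dom}
S^\theta_t(x,y)\le S^0_t(x,y).
\end{equation}
The same holds if the bath is switched on only after some deterministic time.

\subsection{Fluctuation field and test functions}
To a configuration $\eta$ we attach the walk $h^\eta$ with $h^\eta(0)=0$ and $h^\eta(y)-h^\eta(y-1)=1-2\eta_y$. Let $J_t(y)$ be the number of jumps across the bond $y$ up to time $t$. The height is $h_t(y)=h^{\eta(0)}(y)+2J_t(y)$. It satisfies $h_t(y)-h_t(y-1)=1-2\eta_y(t)$ for $y\ne0$. At the origin it has a jump, which records the mass exchanged with the bath.

\begin{definition}
Let $T=2n^{3/2}$. The rescaled height and the integrated density field are
\[
\fh^n_t(u)=n^{-1/2}\big(tT/2-h_{tT}(\lfloor 2nu\rfloor)\big),\qquad
Y^n_t=Y^n(\eta(tT)),\quad Y^n(\eta)(u)=-n^{-1/2}h^\eta(\lfloor2nu\rfloor).
\]
Here $u\in\R$. For $\fh^n$ we also allow $u=0^-$, which stands for the bond $-1$.
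\end{definition}

Under $\nu$, the field $Y^n$ converges to a two-sided Brownian motion of variance $2$, whose law we call $\mu$. Let $\cC$ be the algebra of functions
\[
G(Y)=\Phi\big(Y(b_1)-Y(a_1),\dots,Y(b_k)-Y(a_k)\big),\qquad \Phi\in C_b^\infty(\R^k),
\]
and put $G_n(\eta)=G(Y^n(\eta))$. Let $\cC_0\subset\cC$ consist of those $G$ for which no interval $[a_i,b_i]$ contains $0$. Both spaces are dense in $L^2(\mu)$.

For a bounded interval $I$, let $D_I$ be the weak derivative under $\mu$ in the direction of the function whose derivative is $\mathbf 1_I/|I|$. The \emph{trace} of the Malliavin derivative at the origin is $D_0F=\lim_{\eps\to0}D_{[0,\eps]}F$, when this limit exists in $L^2(\mu)$. The discrete counterpart of this derivative is $D^n_x=\frac{\sqrt n}2\nabla_x$.

\subsection{The KPZ fixed point on the line and on the half-line}\label{sec:known}
A \emph{path} is a curve in (bonds)$\times$(time) made of vertical segments, run forward in time, and of horizontal unit steps taken at times when no adjacent clock rings. Its length $|\gamma|$ is the number of horizontal steps plus twice the number of rings on its vertical segments. Let $d_t(y,z)$ be the least length of a path from $(y,0)$ to $(z,t)$. In the free dynamics a ring at $y$ replaces $h(y)$ by $\min\{h(y)+2,h(y\pm1)+1\}$. Therefore
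\begin{equation}\label{var}
h_t(z)=\min_y\{h_0(y)+d_t(y,z)\}.
\end{equation}
An optimal $y$ is a \emph{minimizer} for $(z,t)$ and an optimal path is a \emph{geodesic}. The same formula holds for TASEP on the sites $x\ge1$ with injection rate $\alpha$, if paths are restricted to $y\ge0$ and the clock at $0$ has rate $\alpha$; see \cite{DZ26}.

We use the following known results.
\begin{itemize}
\item[(K1)] For $t>0$, the function $n^{-1/2}(tT/2-d_{tT}(2nu,2nv))$ converges in law, locally uniformly in $(u,v)$, to the directed landscape $\cL(u,0;v,t)$ \cite[Theorem 1.1]{ACH}. On the half-line it converges to the half-space directed landscape, with boundary parameter $0$ if $\alpha=1/2$ and $-\infty$ if $\alpha=1$ \cite[Theorem 1.3]{DZ26}.
\item[(K2)] In the free stationary TASEP of density $\rho\in[\frac14,\frac34]$, a second class particle started at $0$ satisfies $\PP(|X_t-(1-2\rho)t|>M(1+t)^{2/3})\le Ce^{-M/C}$. For deviations up to order $t$ a stronger bound is proved in \cite{LS}, and larger ones are covered by Poisson tails. At density $1/2$ one has $\operatorname{Var}J_t(0)\lesssim(1+t)^{2/3}$ \cite{BS}.
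\end{itemize}
Let $\cL^+,\cL^-$ be independent half-space landscapes with the critical parameter $0$. Given initial data $\fh_0$, independent of the landscapes, define
\begin{equation}\label{limits}
\fh^0_t(v)=\sup_{u\in\R}\{\fh_0(u)+\cL(u,0;v,t)\},\qquad
\fh^\infty_t(\pm v)=\sup_{u\ge0}\{\fh_0(\pm u)+\cL^\pm(u,0;v,t)\}.
\end{equation}
In the second formula $v\ge0$, and $-0$ means $0^-$. Thus $\fh^0$ is the KPZ fixed point, and $\fh^\infty$ is a pair of half-space KPZ fixed points. To a height $\fh_t$ we associate the field $Y_t$, equal to $\fh_t(u)-\fh_t(0)$ for $u\ge0$ and to $\fh_t(u)-\fh_t(0^-)$ for $u<0$. The transition operators of $Y$ in the two cases \eqref{limits} are denoted by $\cP_t^0$ and $\cP_t^\infty$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\theta_n\in[0,\infty]$ satisfy $\theta_n\sqrt n\to c\in[0,\infty]$, and start the process \eqref{gen} with $\theta=\theta_n$ from $\nu$. Then $\fh^n$ converges in finite-dimensional distributions to a process $\fh^c$ whose law depends only on $c$. Its field $Y$ is a stationary Markov process with marginal $\mu$; let $\cP^c_t$ be its semigroup on $L^2(\mu)$.
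\begin{itemize}
\item[i)] For $c=0$ and $c=\infty$, the process $\fh^c$ is given by \eqref{limits} with $\fh_0\sim\mu$.
\item[ii)] For $c<\infty$ and $F,G\in\cC$, the traces below exist and
\begin{equation}\label{limduh}
\ip G{\cP^c_tF}=\ip G{\cP^0_tF}-2c\int_0^t\ip{D_0\cP^{0*}_{t-s}G}{D_0\cP_s^cF}\,ds .
\end{equation}
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:step}
Let $\theta_n\sqrt n\to c\in[0,\infty]$ and start from the step configuration $\eta_x=\mathbf 1_{x\le0}$. Then $(\fh^n_t)_{t>0}$ converges in finite-dimensional distributions to a process whose law depends only on $c$. The limit is $\cL(0,0;v,t)$ for $c=0$. For $c=\infty$ it is $\cL^\pm(0,0;|v|,t)$ on the two sides of the origin.
\end{theorem}

The variable $\cL(0,0;0,1)$ has the Tracy--Widom GUE law, and $\cL^+(0,0;0,1)$ has the GOE law \cite{BR,BBCS}. So, for step initial data and $\theta=\theta(t)$,
\[
\Big(\frac{t/4-J_t(-1)}{2^{-4/3}t^{1/3}},\ \frac{t/4-J_t(0)}{2^{-4/3}t^{1/3}}\Big)\Longrightarrow
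\begin{cases}(\chi_{\rm GUE},\chi_{\rm GUE})&\text{if }\theta t^{1/3}\to0,\\
(\chi_{\rm GOE},\chi'_{\rm GOE})&\text{if }\theta t^{1/3}\to\infty,\end{cases}
\]
with equal coordinates in the first case and independent ones in the second. The second case includes every fixed $\theta>0$.

\begin{corollary}\label{cor}
For either initial condition, the finite-dimensional laws of the limit $\fh^c$ are continuous in $c\in[0,\infty]$. For $q>0$ the process $q^{-1}\fh^c_{q^3t}(q^2u)$ has the law of $\fh^{qc}$. Different values of $c$ give different laws.
\end{corollary}

\begin{proof}
Continuity follows from the theorems by a diagonal choice of $\theta_n$, and the scaling relation follows on replacing $n$ by $q^2n$. If two values of $c$ gave the same law, these two properties would force $\fh^0$ and $\fh^\infty$ to have the same law. But $\fh^0_t(0)=\fh^0_t(0^-)$, whereas $\fh^\infty_t(0)$ and $\fh^\infty_t(0^-)$ are independent and unbounded above.
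\end{proof}

\begin{remark}
For $0<c<\infty$ the process $\fh^c$ therefore looks like the KPZ fixed point on small scales and like two half-space fixed points on large scales. Formally, \eqref{limduh} adds $-2cD_0^*D_0$ to the generator. This is a Langevin thermostat $\delta_0(-c\,\partial_uY\,dt+2\sqrt c\,dB_t)$ acting on the density $\partial_uY$ at a single point.
\end{remark}

\section{Existence and characterization of limit points}\label{sec:3}

\subsection{Convergence of observables}
Let $f_n$ be uniformly bounded functions on $\{0,1\}^\Z$ and let $F\in L^2(\mu)$. We write $f_n\wto F$ if $\ip{f_n}{G_n}\to\ip FG$ for all $G\in\cC$. The convergence is \emph{strong} if also $\|f_n\|\to\|F\|$. The usual facts follow by approximation with $\cC$. Every uniformly bounded sequence has a weakly convergent subsequence. The $L^1$, $L^2$ and $L^\infty$ norms are weakly lower semicontinuous. The scalar product of a weakly and a strongly convergent sequence converges. Multiplication by $G_n$ preserves both kinds of convergence.

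We call $(f_n)$ \emph{admissible}, with constant $K$, if $|f_n|\le K$ and $|D^n_xf_n|\le K$ for all $x$ and $n$. The sequence $(G_n)$ is admissible for $G\in\cC$. By \eqref{grad}, the semigroups preserve admissibility and the constant.

\begin{lemma}\label{lem:free}
Start from $\nu$. For $\theta_n\equiv0$ and $\theta_n\equiv\infty$ the heights converge to \eqref{limits}. For $G\in\cC$ and $t>0$ we have $P^0_{tT}G_n\to\cP^0_tG$ and $P^\infty_{tT}G_n\to\cP^\infty_tG$ strongly, and $D^n_0P^0_{tT}G_n$ converges strongly.
\end{lemma}

\begin{proof}
The minimizers in \eqref{var} are tight on the scale $n$. On the line this is Lemma~\ref{lem:geo}. On the half-line, a geodesic from $y>Mn$ to $z\le Mn/8$ would, with high probability, meet a free geodesic ending at $Mn/2$. By Lemma~\ref{lem:tight}(c) and Lemma~\ref{lem:geo}, this has small probability for large $M$.

Realize the initial walks and, independently, the metrics of (K1) so that they converge almost surely. The heights then converge in probability, locally uniformly in space. Iterating over successive time intervals gives the first claim, and averaging over the metric gives the second.

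By \eqref{grad}, $D^n_0P^0_{tT}G_n$ equals
\[
\sum_i\E_{\eta,0}\big[\partial_i\Phi(\cdots)\,\mathbf 1\{\lfloor2na_i\rfloor<X_{tT}\le\lfloor2nb_i\rfloor\}\big]+o(1).
\]
Whether $X_{tT}>z$ is decided by comparing, up to an error of $2$, the minima in \eqref{var} over $y<0$ and over $y\ge0$; see \eqref{interface}. In the limit the two corresponding suprema are almost surely different, because $\fh_0+\cL(\cdot,0;v,t)$ is locally absolutely continuous with respect to a Brownian motion \cite{CH}. So the indicators also converge in probability.
\end{proof}

\begin{lemma}\label{lem:height}
Start from $\nu$ and let $\theta_n$ be arbitrary. If $Y^n$ converges in finite-dimensional distributions, so does $\fh^n$, and the limit of $Y^n$ determines that of $\fh^n$.
\end{lemma}

\begin{proof}
For the free process and finitely supported $w$,
\[
\operatorname{Var}\Big(\sum_yw(y)J_t(y)\Big)\le\frac14\sum_zz^2S^0_t(0,z)\sum_yw(y)^2 .
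\]
Indeed, if $w(y)=W(y+1)-W(y)$ with $W$ finitely supported, the sum is $\sum_xW(x)(\eta_x(t)-\eta_x(0))$, whose variance is $\frac14\sum_{x,y}S^0_t(x,y)(W(y)-W(x))^2$. The general case follows by subtracting a remote translate of $w$.

By (K2), the average of $\fh^n_t-\fh^n_0$ over $[M,2M]$ thus has second moment $O(1/M)$ when $\theta=0$. By Lemma~\ref{lem:loc} it tends to zero in probability as $M\to\infty$, uniformly in $n$ and $\theta$. Up to this error, for $u\ge0$,
\[
\fh^n_t(u)=Y^n_t(u)-\frac1M\int_M^{2M}(Y^n_t-Y^n_0)(v)\,dv .
\]
Each $Y^n_t$ is a rescaled simple random walk, hence tight for locally uniform convergence. The claim follows, the left half-line being symmetric.
\end{proof}

In the rest of this section $c<\infty$.

\subsection{The trace at the origin}

\begin{prop}\label{prop:trace}
Let $(f_n)$ be admissible with constant $K$, and let $r,s\ge0$ with $r+s\ge s_0>0$. Suppose that $w_n=P^0_{rT}P^{\theta_n}_{sT}f_n\wto W$ along a subsequence. Then $|D_IW|\le K$ for all $I$, the trace $D_0W$ exists, and $D^n_0w_n\wto D_0W$. Moreover $\|D_0W-D_{[0,\eps]}W\|\le\omega(\eps)$, where $\omega(0+)=0$ and $\omega$ depends only on $K$, $s_0$ and $c$.
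\end{prop}

\begin{proof}
We have $\ip{\nabla_xw}{g}=\ip w{4\bar\eta_xg-\nabla_xg}$. Take $g=G_n$ and average over $x\in2nI$. In the limit this is Gaussian integration by parts. Hence the average of $D_x^nw_n$ over $x\in 2nI$ converges weakly to $D_IW$, and $|D_IW|\le K$. This step applies to the weak limit of any admissible sequence.

Let $\Delta_xw=w|_{\eta_0=0,\eta_x=1}-w|_{\eta_0=1,\eta_x=0}$. This is the average of $\nabla_xw-\nabla_0w$ over $(\eta_0,\eta_x)$. Since $G_n$ changes by $O(n^{-1/2})$ with these two variables,
\[
\ip{D^n_xw_n-D^n_0w_n}{G_n}=\tfrac{\sqrt n}2\ip{\Delta_xw_n}{G_n}+O(n^{-1/2}).
\]
Now $\frac{\sqrt n}2\|\Delta_xw_n\|_{L^1}$ is at most $2K$ times the probability that second class particles started at $0$ and $x$ have not merged by time $s_0T$. Apply Lemma~\ref{lem:merge} with $t$ a small multiple of $T$. It shows that this probability tends to zero, uniformly in $0<x\le2\eps n$, as $n\to\infty$ and then $\eps\to0$.

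So every weak limit point of $D^n_0w_n$ is the $L^1$ limit of $D_{[0,\eps]}W$, at a rate depending only on $K$, $s_0$ and $c$. All these functions are bounded by $K$, so the same holds in $L^2$.
\end{proof}

The uniformity of $\omega$ has the following consequence. If $W_j$ and $W$ are as in the proposition, with the same $K$ and $s_0$, then
\begin{equation}\label{weakcont}
W_j\wto W\text{ in }L^2(\mu)\quad\Longrightarrow\quad D_0W_j\wto D_0W .
\end{equation}

\subsection{The limiting equation}

\begin{prop}\label{prop:mild}
Let $(f_n)$ be admissible and $f_n\wto F$. Every subsequence has a further subsequence along which $P^{\theta_n}_{sT}f_n\wto v_s$ for all $s\ge0$. The map $s\mapsto v_s$ is weakly continuous, and for $G\in\cC$ and $s,h\ge0$,
\begin{equation}\label{mild}
\ip G{v_{s+h}}=\ip G{\cP^0_hv_s}-2c\int_0^h\ip{D_0\cP^{0*}_{h-r}G}{D_0v_{s+r}}\,dr .
\end{equation}
The identity remains true when $G$ is any subsequential weak limit of an admissible sequence.
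\end{prop}

\begin{proof}
The variance bound in (K2) gives $\|P^{0*}_{hT}G_n-G_n\|\lesssim h^{1/3}+n^{-1/2}$. In particular $\cP^0$ is strongly continuous. Since $\theta_nT/4=2\theta_n\sqrt n\cdot n/4$, formula \eqref{duh} shows that $s\mapsto\ip{G_n}{P^{\theta_n}_{sT}f_n}$ changes by $O(h+h^{1/3}+n^{-1/2})$ over an interval of length $h$. A diagonal extraction gives the subsequence and the weak continuity.

In \eqref{duh} the first gradient converges strongly by Lemma~\ref{lem:free}, and the second weakly. Proposition~\ref{prop:trace} identifies both limits. Dominated convergence gives \eqref{mild}.

Now let $G$ be a weak limit of an admissible sequence, so that $|G|,|D_IG|\le K$. Condition $G$ on the increments of $Y$ over a fine finite partition of a large interval, and mollify. This gives $G^j\in\cC$ with $G^j\to G$ in $L^2(\mu)$, whose discretizations are admissible with the same $K$. For $r>0$, both $\cP^{0*}_rG^j$ and $\cP_r^{0*}G$ are covered by the adjoint version of Proposition~\ref{prop:trace}. By \eqref{weakcont} we may let $j\to\infty$ in \eqref{mild}.
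\end{proof}

\section{Uniqueness in law}\label{sec:4}

\subsection{Finite coupling}

\begin{prop}\label{prop:unique}
Let $c<\infty$. The limit $v_t$ in Proposition~\ref{prop:mild} depends only on $F$, $t$ and $c$.
\end{prop}

\begin{proof}
Fix $G\in\cC$. Let $(u_s)$ be a limit point of $P^{\theta*}_{sT}G_n$ for $\theta=c/\sqrt n$, chosen once and for all. We show that $\varphi(a)=\ip{u_a}{v_{t-a}}$ is constant on $[0,t]$. This gives
\begin{equation}\label{dual}
\ip G{v_t}=\ip{u_t}F,
\end{equation}
which proves the proposition.

Put $b=t-a-h$. Apply \eqref{mild} to $v$ tested against $u_a$, and its adjoint version to $u$ tested against $v_b$. The terms $\ip{u_a}{\cP^0_hv_b}$ cancel, and
\[
\varphi(a+h)-\varphi(a)=2c\int_0^h\Big\{\ip{D_0\cP^{0*}_{h-r}u_a}{D_0v_{b+r}}-\ip{D_0u_{a+r}}{D_0\cP^0_{h-r}v_b}\Big\}dr .
\]
The traces are bounded, so $\varphi$ is Lipschitz on $[0,t]$.

By \eqref{weakcont}, the maps $a\mapsto D_0u_a$ and $a\mapsto D_0v_{t-a}$ are weakly continuous on $(0,t)$, hence Bochner measurable. Let $a\in(0,t)$ be a Lebesgue point of both. As $h\to0$, \eqref{weakcont} gives
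\[
D_0\cP^{0*}_{h-r}u_a\wto D_0u_a,\qquad D_0\cP^0_{h-r}v_b\wto D_0v_{t-a},
\]
uniformly in $r\in[0,h]$. The other two factors converge in norm, on average over $r$. So the averages of both scalar products tend to $\ip{D_0u_a}{D_0v_{t-a}}$. Hence $\varphi'=0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $c<\infty$]
Set $\cP^c_tF=v_t$. On $\cC$ this operator is linear and positive, contracts $L^2(\mu)$, and preserves constants and means. It extends to $L^2(\mu)$. By \eqref{dual} the extension agrees with $v_t$ on all weak limits of admissible sequences. Thus $P^{\theta_n}_{tT}f_n\wto\cP^c_tF$ whenever $(f_n)$ is admissible and $f_n\wto F$.

Admissible, weakly convergent sequences are therefore stable under the semigroup as well as under multiplication by $G_n$. It follows that $\cP^c$ is a semigroup, and that for $G^0,\dots,G^k\in\cC$ and $t_0<\dots<t_k$,
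\begin{equation}\label{fdd}
\E\prod_iG^i(Y^n_{t_i})\longrightarrow\big\langle G^0,\cP^c_{t_1-t_0}\big(G^1\cP^c_{t_2-t_1}(\cdots G^k)\big)\big\rangle .
\end{equation}
So $Y^n$ converges to the stationary Markov process with semigroup $\cP^c$, and Lemma~\ref{lem:height} gives the convergence of the heights. Equation \eqref{limduh} is \eqref{mild}. For $c=0$ the limit is identified by taking $\theta_n\equiv0$.
\end{proof}

\subsection{Infinite coupling}
We first show that even a weak bath absorbs almost all second class particles that start within distance $\theta^{-2}$ of it. Let $p_t(x;\eta)$ be the probability under $\PP_{\eta,x}$ that the particle is alive at time $t$, and let $k_t=1-p_t$. We write $p_t(x)$ and $k_t(x)$ for the $\nu$-averages, and add a star for the adjoint dynamics.

\begin{lemma}\label{lem:absorb}
There is $\kappa>0$ such that, for all small $\theta$, for $R=\lfloor\kappa\theta^{-2}\rfloor$ and all $t>0$,
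\[
\frac1R\sum_{|x|\le R}p^*_t(x)\lesssim(\theta t^{1/3})^{-0.98}.
\]
\end{lemma}

\begin{proof}
\emph{Survival from the origin.} We have $k_t(x)=\theta\int_0^tS^\theta_s(x,0)\,ds$. By adjointness and reflection, $\sum_xS^\theta_s(x,0)=p_s(0)$. Hence
\begin{equation}\label{mass}
\sum_xk_t(x)=\theta\int_0^tp_s(0)\,ds\ge\theta t\,p_t(0).
\end{equation}
For $t,M\ge1$, the left side is $\lesssim Mt^{2/3}+\theta te^{-M/C}$, by $k_t\le1$, \eqref{dom} and (K2). Taking $M=C\log(2+\theta t^{1/3})$ gives
\begin{equation}\label{p0}
p_t(0)\lesssim(\theta t^{1/3})^{-0.99}.
\end{equation}

Choose $\tau=C_0\theta^{-3}$ with $C_0\ge2$ so large that $k_\tau(0)\ge3/4$. The bounded functions
\[
A=\theta\int_0^\tau P^\theta_r\bar\eta_0\,dr,\qquad B=\theta\int_0^tP_s^{\theta*}\bar\eta_0\,ds
\]
satisfy $\nabla_xA=k_\tau(x;\cdot)$ and $\nabla_xB=k^*_t(x;\cdot)$. So $k_\tau(x)-k_\tau(0)=\int\Delta_xA\,d\nu$, and its absolute value is at most the probability that particles started at $0$ and $x$ fail to merge by time $\tau$. By Lemma~\ref{lem:merge}, for a suitable $\kappa$,
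\begin{equation}\label{kill}
k_\tau(x)\ge1/2\qquad\text{for }|x|\le R .
\end{equation}

\emph{A covariance identity.} Let $N_\sigma$ be the operator that keeps each coordinate with probability $\sigma$ and resamples it otherwise. Expansion in products of the $\bar\eta_x$ gives
\[
4\ip BA=\sum_x\int_0^1\ip{\nabla_xB}{N_\sigma\nabla_xA}\,d\sigma .
\]
On the other hand,
\[
4\ip BA=\theta^2\int_0^\tau\!\!\int_0^tS^\theta_{r+s}(0,0)\,ds\,dr=\theta\int_0^\tau\big(p_r(0)-p_{t+r}(0)\big)\,dr .
\]
Subtracting both expressions from the identity in \eqref{mass} at time $\tau$, we obtain
\begin{equation}\label{cov}
\sum_x\int_0^1\ip{p^*_t(x;\cdot)}{N_\sigma k_\tau(x;\cdot)}\,d\sigma=\theta\int_0^\tau p_{t+r}(0)\,dr\lesssim R\,p_t(0).
\end{equation}

All terms on the left are nonnegative. Borell's reverse hypercontractive inequality \cite{Bo} states that $\ip f{N_\sigma g}\ge\|f\|_{L^p}\|g\|_{L^q}$ for $f,g\ge0$ and $p,q\in(0,1)$ with $\sigma^2\le(1-p)(1-q)$. Take $p=1/1.01$, $q=1/2$ and $\sigma\le1/20$. For $f,g$ with values in $[0,1]$ the lower bound is at least $(\int f)^{1.01}(\int g)^2$. By \eqref{kill} and \eqref{cov}, $\sum_{|x|\le R}p_t^*(x)^{1.01}\lesssim Rp_t(0)$. Jensen's inequality and \eqref{p0} finish the proof.
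\end{proof}

\begin{prop}\label{prop:strong}
Suppose $c_n:=\theta_n\sqrt n\to\infty$. For $G\in\cC_0$ and $t>0$,
\[
\|(P^{\theta_n}_{tT}-P^\infty_{tT})G_n\|^2\lesssim c_n^{-1/7}+n^{-1/84}.
\]
\end{prop}

\begin{proof}
Write $\theta=\theta_n$, which we may assume finite. The sequence $g=(P^\theta_{tT}-P^\infty_{tT})G_n$ is admissible, and we must bound $\ip g{(P^\theta_{tT}-P^\infty_{tT})G_n}$. Put $u_s=P^{\theta*}_sg$ and $v_s=P^\infty_sG_n$. The function $G_n$ does not depend on the sites $|x|\le an$, for some $a>0$. So \eqref{grad} and Lemma~\ref{lem:half} give, for all $s\ge0$ and $R\ge1$,
\begin{equation}\label{vbound}
\|\nabla_xv_s\|^2\lesssim n^{-1}(R/n)^{2/3},\qquad|x|\le R .
\end{equation}

\emph{The case $\theta\ge n^{-1/7}$.} If $v$ does not depend on $\eta_0$, then $L_\infty v=E_0L_0v$ and
\[
(L_\theta-L_\infty)v=\bar\eta_0\big[(1-\eta_1)\nabla_1v+\eta_{-1}\nabla_{-1}v\big].
\]
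Differentiating $\|u_s\|^2$ gives $\theta\int_0^\infty\|\nabla_0u_s\|^2ds\le2\|g\|^2$. By Duhamel's formula and \eqref{vbound} with $R=1$, the quantity to be estimated is at most
\[
\int_0^{tT}\|\nabla_0u_s\|\big(\|\nabla_1v_{tT-s}\|+\|\nabla_{-1}v_{tT-s}\|\big)ds\lesssim\theta^{-1/2}(Tn^{-5/3})^{1/2}\lesssim n^{-1/84}.
\]

\emph{The case $\theta<n^{-1/7}$.} Take $R$ from Lemma~\ref{lem:absorb}, so that $R/n$ is of order $c_n^{-2}$. Let $m=\lceil c_n^{3.01}\rceil$ and $\tau=tT/m$. For large $n$ we have $\tau\ge1$ and $R/\tau^{2/3}\gtrsim c_n^{1/150}$. With $Q=P^\theta_\tau-P^\infty_\tau$,
\[
\ip g{(P^\theta_{tT}-P^\infty_{tT})G_n}=\sum_{j=0}^{m-1}\ip{u_{j\tau}}{Qv_{(m-j-1)\tau}} .
\]
We split each term as
\[
\ip u{Qv}=\ip u{QE_Rv}+\ip{Q^*E_Ru}{(1-E_R)v}+\ip{(1-E_R)u}{Q(1-E_R)v}.
\]
The functions $E_Ru$ and $E_Rv$ are admissible and depend only on the sites $|x|>R$. By Lemma~\ref{lem:loc}, the first two terms are $\lesssim\exp(-c_n^{1/150}/C)$. Their sum over $j$ is negligible.

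For the third term we use $\|Q\|\le2$ and $\|(1-E_R)f\|^2\le\sum_{|x|\le R}\|\nabla_xf\|^2$. By \eqref{grad}, $\|\nabla_xu_s\|^2\lesssim n^{-1}p^*_s(x)$. Hence Lemma~\ref{lem:absorb} and \eqref{vbound} give
\[
\|(1-E_R)u_{j\tau}\|\lesssim c_n^{-1}\min\big\{1,(c_n(j/m)^{1/3})^{-0.49}\big\},\qquad\|(1-E_R)v_s\|\lesssim c_n^{-5/3}.
\]
The sum over $j$ of the products is $\lesssim m\,c_n^{-1.49-5/3}\lesssim c_n^{-1/7}$.
\end{proof}

The last estimate needs the exponent $2/3$ in \eqref{vbound} to be larger than $1/2$. The averaged survival probability decays only with exponent $1/2$. This is why Lemma~\ref{lem:half} uses two copies of the dynamics.

\begin{proof}[Proof of Theorem~\ref{thm:main} for $c=\infty$]
By Proposition~\ref{prop:strong} and Lemma~\ref{lem:free}, $P^{\theta_n}_{tT}G_n\to\cP^\infty_tG$ strongly for $G\in\cC_0$. The semigroups are contractions and $\cC_0$ is dense. So $P^{\theta_n}_{tT}f_n\to\cP^\infty_tF$ strongly whenever $f_n\to F$ strongly. This gives \eqref{fdd} with $c=\infty$. We conclude by Lemmas~\ref{lem:height} and~\ref{lem:free}.
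\end{proof}

\section{Step initial data}\label{sec:5}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Let $\zeta^a$ be a product configuration with density $\frac12+an^{-1/2}$ on $(-n,0]$, density $\frac12-an^{-1/2}$ on $[1,n]$, and density $\frac12$ elsewhere. Its density with respect to $\nu$ is uniformly integrable, and is asymptotically the exponential of an affine function of $Y^n_0(\pm\frac12)$. By Theorem~\ref{thm:main}, the heights started from $\zeta^a$ converge to a limit that depends only on $a$ and $c$.

We show that the rescaled heights started from $\zeta^a$ and from the step $\zeta^\infty$ are close in probability as $n\to\infty$ and then $a\to\infty$, uniformly in $\theta\in[0,\infty]$. This gives convergence to a limit depending only on $c$. The cases $c=0,\infty$ are then identified by (K1), on taking $\theta_n\equiv0,\infty$.

Couple the initial data with $\omega\sim\nu$ so that $\omega\le\zeta^a\le\zeta^\infty$ on $x\le0$, with the reverse order on $x\ge1$. Fix a small $\eps$ and a large $M$, and put $s=\eps T$.

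\emph{Step 1: the bath may be switched off until time $s$.} Let $\zeta$ be $\zeta^a$ or $\zeta^\infty$. On $x\ge1$, the process started from $\zeta$ lies below the half-line TASEP with injection rate $1$ and the same initial data. The number of discrepancies between them is the difference of their currents through the bond $0$.

The current of the half-line process is largest when it starts empty. By (K1) it is therefore at most $s/4+O(s^{1/3})$ in probability. The current of the process with the bath is at least that started from $\omega$: adding a particle at $x\le0$, or removing one at $x\ge1$, cannot decrease it. The current from $\omega$ is $s/4+O(s^{1/3})$ in probability, uniformly in $\theta$, by Theorem~\ref{thm:main} and the compactness of $[0,\infty]$.

We apply this to $\theta$ and to $0$, on both half-lines. The configurations at time $s$ with and without the bath thus differ at $O(\eps^{1/3}\sqrt n)$ sites in probability, and their heights differ by the same order. Each discrepancy changes any later current by at most one. So switching off the bath during $[0,s]$ changes $\fh^n$ by $O(\eps^{1/3})$ in probability, uniformly in $a$ and $\theta$.

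\emph{Step 2: comparison at time $s$.} Let $\xi^a,\xi^\infty$ be the free evolutions of $\zeta^a,\zeta^\infty$ at time $s$. The difference $e$ between the heights of $\xi^\infty$ and $\xi^a$ is nonnegative by \eqref{var}. It is first nonincreasing and then nondecreasing, since discrepancies of opposite signs cannot cross. So in the window $[-Mn,Mn]$, both $e$ and the number of discrepancies are at most $e(-Mn)+e(Mn)+1$.

The rescaled initial height of $\zeta^a$ converges to a Brownian motion minus $4a\min(|u|,\frac12)$. As $a\to\infty$, the corresponding supremum in \eqref{limits} tends to $\cL(0,0;v,\eps)$. Hence $e(\pm Mn)/\sqrt n\to0$ in probability as $n\to\infty$ and then $a\to\infty$.

Let $\xi$ equal $\xi^\infty$ in the window and $\xi^a$ outside it. In the same limit, the later currents from $\xi$ and from $\xi^a$ differ by $o(\sqrt n)$.

\emph{Step 3: the data outside the window do not matter.} It remains to compare $\xi$ and $\xi^\infty$, run with the bath during $[s,tT]$. Let $\omega'$ be the free evolution of $\omega$ at time $s$. On $x\ge1$, both $\xi$ and $\xi^\infty$ lie below the evolution of $\omega$ with injection rate $1$. By \eqref{hat}, they lie below $\omega'$ on $x>Mn/4$, except with probability $Ce^{-M/C}$. By Lemma~\ref{lem:geo}, with a similar exception, all free geodesics of $\omega'$ on $[s,tT]$ that end at $Mn/2$ stay in $[Mn/4,3Mn/4]$.

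On these events, Lemma~\ref{lem:tight}(c) shows that no tight path for $\xi$ or $\xi^\infty$ leads from $y>Mn$ to a bond $z\in[1,Mn/8]$. The heights at such $z$ are therefore, for both processes, the same function of the initial heights in the window and of the heights at the bond $0$. The same holds on the left. By induction over the rings of the bath and of the bonds $-1$ and $0$, the two processes have equal currents throughout $[-Mn/8,Mn/8]$.

We conclude by letting $n\to\infty$, $a\to\infty$, $M\to\infty$ and $\eps\to0$, in this order.
\end{proof}

\appendix

\section{Second class particles and geodesics}\label{app:A}

Paths that exchange their order must meet. Switching them at a meeting point gives
\begin{equation}\label{quad}
d_t(y,z)+d_t(y',z')\le d_t(y,z')+d_t(y',z),\qquad y\le y',\ z\le z'.
\end{equation}
So the leftmost and the rightmost minimizers are nondecreasing in $z$.

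Adding a particle at $x$ lowers the height by $2$ on $y\ge x$ and, at time $t$, on $z\ge X_t$. Comparing \eqref{var} for the two configurations, we find
\begin{equation}\label{interface}
X_t>z\quad\Longrightarrow\quad(z,t)\text{ has a minimizer }y<x,
\end{equation}
whatever the value of $\eta_x$. The converse holds if $\eta_x=1$. These facts hold for the free process and on the half-line.

The next lemma is a standard chaining estimate, in the spirit of \cite{BSS14}.

\begin{lemma}\label{lem:geo}
Consider the free stationary TASEP of density $\rho\in[\frac14,\frac34]$, and let $t,M\ge1$. Except with probability $Ce^{-M/C}$, all geodesics ending at $(z,t)$ stay within $Mt^{2/3}$ of the line $s\mapsto z-(1-2\rho)(t-s)$.
\end{lemma}

\begin{proof}
By symmetry we treat deviations to the left. Suppose there is a minimizer $y<x$, and let $x+j$ be the first occupied site in $[x,\infty)$. By the converse of \eqref{interface}, the second class particle from $x+j$ ends to the right of $z$. The variable $j$ is geometric. Summing over $j$ with the Cauchy--Schwarz inequality and (K2) gives the claimed bound at time $0$.

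Now divide $[0,t]$ dyadically, down to intervals with length in $[1,2)$. Put $r_j=Mt^{2/3}2^{-j/2}$. For each interval of level $j$, consider the point at its final time that lies $r_0+\dots+r_{j-1}$ to the left of the line. We require that its leftmost minimizer over the interval deviate by at most a further $r_j$. By stationarity, the total probability of failure is $\lesssim\sum_j2^j\exp(-M2^{j/6}/C)$. Otherwise, by monotonicity, every geodesic deviates by at most $\sum_jr_j\le4Mt^{2/3}$ at all division times.

Finally, if a geodesic makes an excursion of depth $r$ to the left of a bond, that bond rings at least $r$ times during the excursion. For $r=Mt^{2/3}$ and one given bond in each of the shortest intervals, this has total probability $\lesssim te^{-r}$.
\end{proof}

With the bath, \eqref{var} survives away from the origin. Call a path $\gamma$ from $(y,s)$ to $(z,t)$ \emph{tight} if $h_t(z)=h_s(y)+|\gamma|$.

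\begin{lemma}\label{lem:tight}
Let $\theta\in[0,\infty]$. Consider paths that lie in $\{y\ge1\}$, except that they may begin with a step from the bond $0$.
\begin{itemize}
\item[(a)] Every such path satisfies $h_t(z)\le h_s(y)+|\gamma|$. In particular, pieces of tight paths are tight.
\item[(b)] Every $(z,t)$ with $z\ge1$ is the endpoint of a tight path that starts at time $0$ or at the bond $0$.
\item[(c)] Let $\beta\subset\{y\ge1\}$ be a free geodesic for an initial configuration $\omega$, starting at $y'$. Let $\gamma$ be a tight path from $(y,0)$ that meets $\beta$, with $y\ge y'$ and $\eta_x(0)\le\omega_x$ for $y'<x\le y$. Then $\gamma$ up to the meeting point, followed by $\beta$, is a free geodesic for $\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
On $y\ge1$ the heights follow the free update rule. This gives (a), and tracing the updates backwards gives (b). In (c), let $\gamma',\beta'$ be the pieces before the meeting point. By (a), $h_0(y)+|\gamma'|\le h_0(y')+|\beta'|$. Since $h^\omega(y)-h^\omega(y')\le h_0(y)-h_0(y')$, the same inequality holds for $h^\omega$.
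\end{proof}

\section{Estimates with two copies of the dynamics}\label{app:B}

Let $g$ be a walk, independent of $\eta$, with i.i.d.\ steps $\pm1$ of mean $2\lambda\in(0,\frac12]$. It is the height of a Bernoulli configuration of density $\frac12-\lambda$. For $1\le R\le\lambda^{-2}/2$ define
\[
\pi_{R,\lambda}(\eta)=\PP\Big(\min_{[0,R]}(h^\eta+g)\le\min_{[R,\lambda^{-2}]}(h^\eta+g)\ \Big|\ \eta\Big).
\]
The second moment of $\pi_{R,\lambda}$ is governed by the capture problem with two pursuers of \cite{BG}.

\begin{lemma}\label{lem:walk}
Under $\nu$,
\[
\E\big[\pi_{R,\lambda}^2\,\big|\,\eta_1,\dots,\eta_R\big]\lesssim\lambda^{7/5}\big(\sqrt R+\operatorname{osc}_{[0,R]}h^\eta\big)^{7/5}.
\]
\end{lemma}

\begin{proof}
Let $g^1,g^2$ be independent copies of $g$, and condition on the first $R$ steps of all three walks. We need the probability that the planar walk $(h^\eta+g^1,h^\eta+g^2)$ stays in an open quadrant for at least $\lambda^{-2}/2$ steps. It starts at a distance $r\ge1$ from the corner, where $r$ is bounded by a constant times the sum of the three oscillations on $[0,R]$.

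Without drift the two coordinates have correlation $1/2$. A linear map that normalizes the covariance turns the quadrant into a wedge of angle $2\pi/3$. For a centred walk with bounded steps and identity covariance, the exit time $\tau$ from a wedge of angle $\phi$ satisfies $\E\tau^{\beta/2}\lesssim1+r^\beta$ for all $\beta<\pi/\phi$ (\cite[Theorem 3.1]{McC}; see also \cite{DW}). So the probability is $\lesssim(\lambda r)^\beta$ for each $\beta<3/2$.

Over $\lambda^{-2}$ steps, all moments of the density that produces the drift are bounded. H\"older's inequality gives the bound $(\lambda r)^{7/5}$ with drift. We conclude by averaging over the first $R$ steps of $g^1$ and $g^2$.
\end{proof}

\begin{lemma}\label{lem:half}
For the half-line TASEP with injection rate $1/2$, for all $t\ge0$, $z\ge1$ and $1\le x\le R$,
\[
\int\PP_{\eta,x}(X_t>z)^2\,d\nu\lesssim(R/z)^{2/3}.
\]
\end{lemma}

\begin{proof}
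We may assume that $z/R$ is large. Let $g$ be as above, independent of the clocks, with $\lambda^2=C_1z^{-1}\log(z/R)$ and $C_1$ a large constant. Put $g'(y)=\min_{w\ge0}\{d_t(y,w)+g(w)\}$. Reversing time, we see that $g'$ is the height of a half-line TASEP with injection rate $1/2$, started from density $\frac12-\lambda$. With injection rate $\frac12-\lambda$ this process would be stationary. By attractiveness, the increments of $g'$ are therefore at most those of a copy of $g$ that is independent of $\eta$.

Let $\mathcal A$ be the event that $h_t+g$ attains its minimum over $[0,\infty)$ at some $z^*\le z$. Since $h_t+g$ is a random walk with drift $2\lambda$, we have $\PP(\mathcal A^c)\lesssim e^{-\lambda^2z/C}\le R/z$.

Suppose that $\mathcal A$ occurs and $X_t>z$. By \eqref{interface} and monotonicity, $(z^*,t)$ has a minimizer $y<x$. This $y$ minimizes $h_0+g'$, because $\min(h_0+g')=\min(h_t+g)$. It follows that
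\[
\PP_{\eta,x}(X_t>z)\le\pi_{R,\lambda}(\eta)+\PP(\mathcal A^c\mid\eta).
\]
By Lemma~\ref{lem:walk}, $\E\pi^2_{R,\lambda}\lesssim(\lambda^2R)^{7/10}\lesssim(R/z)^{2/3}$.
\end{proof}

For the free process, let $\varrho_t(I;\eta)$ be the probability, given the initial configuration $\eta$, that some geodesic on $[0,t]$ starts in the interval $I$.

\begin{lemma}\label{lem:root}
For each $\eps>0$ and all $t,R\ge1$, we have $\nu\big(\varrho_t([0,R];\cdot)>\eps\big)\le C_\eps(R/t^{2/3})^{5/4}$.
\end{lemma}

\begin{proof}
Put $\ell=t^{2/3}$. We may assume that $\ell/R$ is large. Let $M=C_1\log(\ell/R)$ and $\lambda=Mt^{-1/3}$. Take $g$ two-sided and put $g'(y)=\min_z\{d_t(y,z)+g(z)\}$. This is a stationary TASEP run backwards in time. So $g'$ is independent of $\eta$, and its increments have the law of those of $g$.

By Lemma~\ref{lem:geo} and monotonicity, the following holds on an event $\mathcal A$ with $\PP(\mathcal A^c)\lesssim e^{-M/C}$. Every geodesic that starts in $[0,R]$ ends at some $z\ge-M\ell$. For every $y\le\lambda^{-2}$, the minimum defining $g'(y)$ is attained at some $z'\le-M\ell$; here we use $2\lambda t=2M\ell$.

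Suppose that $\mathcal A$ occurs and that a geodesic leads from $w\in[0,R]$ to $z$. For $y\in[R,\lambda^{-2}]$, inequality \eqref{quad} gives
\[
g'(w)-g'(y)\le d_t(w,z')-d_t(y,z')\le d_t(w,z)-d_t(y,z)\le h_0(y)-h_0(w).
\]
Hence $\varrho_t([0,R];\eta)\le\pi_{R,\lambda}(\eta)+\PP(\mathcal A^c\mid\eta)$.

The mirror argument gives a similar bound with a function $\pi'$ that looks to the left of $[0,R]$. Given $\eta_1,\dots,\eta_R$, the functions $\pi_{R,\lambda}$ and $\pi'$ are independent. So Lemma~\ref{lem:walk} gives
\[
\E(\pi_{R,\lambda}\pi')^2\lesssim(RM^2/\ell)^{7/5}\lesssim(R/\ell)^{5/4}.
\]
For $C_1$ large, Markov's inequality finishes the proof.
\end{proof}

We next need pairs of second class particles. For $x_1<x_2$, take a background distributed as $\nu$ conditioned on $\eta_{x_1}=\eta_{x_2}=0$. Let $X^i$ be the second class particle obtained by adding a particle at $x_i$ alone. The two \emph{merge} if they meet before either is killed. Until they merge or one is killed, $X^1<X^2$. During this time the first configuration has its height lower by $2$ on the bonds of $[X^1,X^2)$, and the heights agree elsewhere. Averaging $\nabla_{x_2}-\nabla_{x_1}$ over $(\eta_{x_1},\eta_{x_2})$ shows that, for bounded $\phi$,
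\begin{equation}\label{pair}
\E\big[\phi(X^2_t)-\phi(X^1_t)\big]=\sum_z\phi(z)\big(S^\theta_t(x_2,z)-S^\theta_t(x_1,z)\big).
\end{equation}

\begin{lemma}\label{lem:sup}
We have $S^0_t(x,y)\lesssim t^{-2/3}$ for all $x,y$ and $t>0$.
\end{lemma}

\begin{proof}
Let $Z_t(z)$ be the leftmost minimizer for $(z,t)$, and let $r(t)$ be the density of the range of $Z_t$. The level sets of $Z_t$ form a stationary partition of $\Z$ into intervals. By mass transport, the density of these intervals is also $r(t)$.

We have $Z_{2t}=Z_t\circ Z'$, where $Z'$ is the corresponding map for the time interval $[t,2t]$. So $r(2t)$ is the density of those level intervals $I$ of $Z_t$ that meet the range of $Z'$. Given the past up to time $t$, this happens with probability at most $\varrho_t(I;\eta(t))$.

The intervals with $\varrho_t\le1/2$ contribute at most $r(t)/2$. An interval with between $2^j$ and $2^{j+1}$ points contains a point of $2^j\Z$, and lies within distance $2^{j+1}$ of it. By Lemma~\ref{lem:root}, such intervals with $\varrho_t>1/2$ have density $\lesssim2^{-j}\min\{1,(2^jt^{-2/3})^{5/4}\}$. Summing over $j$ gives
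\[
r(2t)\le r(t)/2+Ct^{-2/3},\qquad t\ge1 .
\]
Since $1/2<2^{-2/3}$, it follows that $r(t)\lesssim t^{-2/3}$.

Apply \eqref{pair} with $\theta=0$, $(x_1,x_2)=(0,1)$ and $\phi=\mathbf 1_{(z,\infty)}$. It gives $S^0_t(0,z)=\PP(X^1_t\le z<X^2_t)$. On this event $0$ is the only minimizer for $(z,t)$ in the first configuration, whose law is at most $4\nu$. So $S^0_t(0,z)\le4r(t)$.
\end{proof}

\section{Replacement lemmas}\label{app:C}

The first lemma replaces the dynamics far from the origin by the free one, uniformly in the strength of the bath. The second replaces a second class particle at the origin by a nearby one.

\begin{lemma}\label{lem:loc}
Let $\theta\in[0,\infty]$, $t\ge1$ and $R=Mt^{2/3}$ with $M\ge1$. Run the process $\eta^\theta$ with the bath and the free process $\eta^0$ from the same $\eta\sim\nu$. Let $N$ be the number of sites $|x|>R$ at which they differ at time $t$. Then $\E\min\{N/\sqrt R,1\}\lesssim e^{-M/C}$.
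\end{lemma}

\begin{proof}
We treat $x>R$. Let $\hat\eta$ be the half-line TASEP with injection rate $1$ started from $\eta$. Then $\eta^\theta\le\hat\eta$ on $x\ge1$. The height of $\hat\eta$ is given by \eqref{var} with paths restricted to $y\ge0$. If a free geodesic to $(R,t)$ stays in $y\ge0$, the same is true of some free geodesic to $(z,t)$, for each $z\ge R$. By Lemma~\ref{lem:geo},
\begin{equation}\label{hat}
\PP(\mathcal A_R^c)\lesssim e^{-M/C},\qquad\text{where }\mathcal A_R=\{\hat\eta_x(t)=\eta^0_x(t)\text{ for all }x>R\}.
\end{equation}
On $\mathcal A_R$ we have $\eta^\theta(t)\le\eta^0(t)$ on $x>R$. The number of discrepancies in $(R,2R]$ is then $\Sigma=\sum_{R<x\le2R}(\eta^0_x(t)-\eta^\theta_x(t))$. Both configurations have law $\nu$, so $\E\Sigma=0$ and $\E\Sigma^2\lesssim R$. Hence
\[
\E[\Sigma;\mathcal A_R]=-\E[\Sigma;\mathcal A_R^c]\lesssim\sqrt R\,e^{-M/C}.
\]
Apply this with $2^jR$ in place of $R$ and sum over $j\ge0$, using $\mathcal A_R\subset\mathcal A_{2^jR}$.
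\end{proof}

\begin{lemma}\label{lem:merge}
For every $\eps>0$ there are $a\in(0,1)$ and $t_0$ with the following property. If $t\ge t_0$, $\theta t^{1/3}\le a$ and $|x_1|,|x_2|\le at^{2/3}$, then $X^1$ and $X^2$ merge by time $2t$ with probability at least $1-\eps$. This remains true if the bath is switched on only after a deterministic time.
\end{lemma}

\begin{proof}
Put $\ell=t^{2/3}$. We choose small constants $b_1,b_2,b_3,a$ in this order. Each exceptional event below then has probability $O(\eps)$, which suffices.

\emph{Position at time $t$.} By \eqref{dom} and Lemma~\ref{lem:sup}, the probability that either particle is killed by time $t$ is $\lesssim\theta\int_0^ts^{-2/3}ds\lesssim a$. For the same reason $\sum_z|S^\theta_t-S^0_t|(x_i,z)\lesssim a$. By \eqref{dom}, Lemma~\ref{lem:sup} and (K2), we may assume that $b_1\ell\le|X^i_t|\le\ell/b_1$.

Apply \eqref{pair} with $\phi(z)$ equal to $z/\ell$ truncated at $\pm1/b_1$. The right side is $\lesssim a/b_1$, by translation invariance of $S^0$. When both particles are alive, $\phi(X^2_t)\ge\phi(X^1_t)$. By Markov's inequality we may therefore assume that $X^2_t-X^1_t\le b_3\ell$.

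Suppose the particles have not merged, and let $I$ be the set of bonds $[X^1_t,X^2_t)$. By symmetry we take it to lie to the right of the origin. Let $\xi$ be the first of the two configurations at time $t$. Its law is at most $4\nu$. We take $t$ as the new origin of time and put $t'=b_2t$.

\emph{Free geodesics of $\xi$ on $[0,t']$.} By Lemma~\ref{lem:geo}, for small $b_2$ we may assume that some free geodesic $\beta$ stays in $[b_1\ell/4,3b_1\ell/4]$. It separates $I$ from the bath.

There is a deterministic family of $O(1/(b_1b_3))$ intervals of length $2b_3\ell$, one of which must contain $I$. By Lemma~\ref{lem:root},
\[
\PP\big(\varrho_{t'}(I;\xi)>\eps\big)\lesssim C_\eps(b_1b_3)^{-1}(b_3b_2^{-2/3})^{5/4}.
\]
This is small for small $b_3$. So we may also assume that no free geodesic on $[0,t']$ starts in $I$.

\emph{Conclusion.} We claim that the particles now merge by time $t'$. Suppose not. If $X^1$ does not reach the origin by time $t'$, let $s=t'$ and $z=X^1_s$. Otherwise let $s$ be a time just before it first does so, and let $z=X^1_s=1$. Up to time $s$ the two heights agree at the bond $0$, while at $(z,s)$ the first is strictly lower. By Lemma~\ref{lem:tight}(a,b), a tight path $\gamma$ of the first process leads from $I$ at time $0$ to $(z,s)$.

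If $\gamma$ meets $\beta$, Lemma~\ref{lem:tight}(c) produces a free geodesic starting in $I$. If it does not, then $s=t'$ and $z$ lies to the right of $\beta$. Some free geodesic to $(z,t')$ stays weakly to the right of $\beta$. By Lemma~\ref{lem:tight}(a), the height at $(z,t')$ is then at most the free height. So $\gamma$ itself is a free geodesic starting in $I$. Both cases contradict our assumption.
\end{proof}

\begin{thebibliography}{BDGS}
\small
\bibitem[ACH]{ACH} A. Aggarwal, I. Corwin, M. Hegde, Scaling limit of the colored ASEP and stochastic six-vertex models, arXiv:2403.01341.
\bibitem[BBCS]{BBCS} J. Baik, G. Barraquand, I. Corwin, T. Suidan, Pfaffian Schur processes and last passage percolation in a half-quadrant, \emph{Ann. Probab.} 46 (2018).
\bibitem[BR]{BR} J. Baik, E. Rains, The asymptotics of monotone subsequences of involutions, \emph{Duke Math. J.} 109 (2001).
\bibitem[BS]{BS} M. Bal\'azs, T. Sepp\"al\"ainen, Order of current variance and diffusivity in the asymmetric simple exclusion process, \emph{Ann. of Math.} 171 (2010).
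\bibitem[BSS19]{BSS19} R. Basu, S. Sarkar, A. Sly, Coalescence of geodesics in exactly solvable models of last passage percolation, \emph{J. Math. Phys.} 60 (2019).
\bibitem[BSS14]{BSS14} R. Basu, V. Sidoravicius, A. Sly, Last passage percolation with a defect line and the solution of the slow bond problem, arXiv:1408.3464.
\bibitem[BDGS]{BDGS} C. Bernardin, A. Djurdjevac, P. Gon\c calves, L. Schnee, Derivation of stochastic Burgers on the line with a Dirichlet boundary condition at the origin, arXiv preprint, December 2025.
\bibitem[Bo]{Bo} C. Borell, Positivity improving operators and hypercontractivity, \emph{Math. Z.} 180 (1982).
\bibitem[BG]{BG} M. Bramson, D. Griffeath, Capture problems for coupled random walks, in \emph{Random Walks, Brownian Motion, and Interacting Particle Systems}, Birkh\"auser, 1991.
\bibitem[CP]{CP} E. Cator, L. Pimentel, On the local fluctuations of last-passage percolation models, \emph{Stochastic Process. Appl.} 125 (2015).
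\bibitem[Ch]{Ch} K. Chen, Half-space polynuclear growth: KPZ universality, arXiv:2611.01475.
\bibitem[CH]{CH} I. Corwin, A. Hammond, Brownian Gibbs property for Airy line ensembles, \emph{Invent. Math.} 195 (2014).
\bibitem[DOV]{DOV} D. Dauvergne, J. Ortmann, B. Vir\'ag, The directed landscape, \emph{Acta Math.} 229 (2022).
\bibitem[DZ24]{DZ24} D. Dauvergne, L. Zhang, Characterization of the directed landscape from the KPZ fixed point, arXiv:2412.13032.
\bibitem[DZ26]{DZ26} D. Dauvergne, L. Zhang, The directed landscape in half-space, arXiv:2604.10020.
\bibitem[DW]{DW} D. Denisov, V. Wachtel, Random walks in cones, \emph{Ann. Probab.} 43 (2015).
\bibitem[FGN]{FGN} T. Franco, P. Gon\c calves, A. Neumann, Phase transition in equilibrium fluctuations of symmetric slowed exclusion, \emph{Stochastic Process. Appl.} 123 (2013).
\bibitem[GJ]{GJ} P. Gon\c calves, M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, \emph{Arch. Ration. Mech. Anal.} 212 (2014).
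\bibitem[GPS]{GPS} P. Gon\c calves, N. Perkowski, M. Simon, Derivation of the stochastic Burgers equation with Dirichlet boundary conditions from the WASEP, \emph{Ann. H. Lebesgue} 3 (2020).
\bibitem[GP]{GP} M. Gubinelli, N. Perkowski, Energy solutions of KPZ are unique, \emph{J. Amer. Math. Soc.} 31 (2018).
\bibitem[LS]{LS} B. Landon, P. Sosoe, Tail estimates for the stationary stochastic six vertex model and ASEP, arXiv:2308.16812.
\bibitem[MQR]{MQR} K. Matetski, J. Quastel, D. Remenik, The KPZ fixed point, \emph{Acta Math.} 227 (2021).
\bibitem[McC]{McC} T. McConnell, Exit times of $N$-dimensional random walks, \emph{Z. Wahrsch. Verw. Gebiete} 67 (1984).
\bibitem[QS]{QS} J. Quastel, S. Sarkar, Convergence of exclusion processes and the KPZ equation to the KPZ fixed point, \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem[SS]{SS} T. Sepp\"al\"ainen, X. Shen, Coalescence estimates for the corner growth model with exponential weights, \emph{Electron. J. Probab.} 25 (2020).
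\bibitem[Y]{Y} K. Yang, Half-space KPZ equation from a class of nonlinear SPDEs, arXiv:2609.40352.
\bibitem[Z]{Z} X. Zhang, TASEP in half-space, arXiv:2409.09974.
\end{thebibliography}
\end{document}
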